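\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\AI}{\operatorname{AI}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
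\newcommand{\ol}[1]{\overline{#1}}

\title[Monodromy of automorphic Galois representations]{The monodromy groups of polarized automorphic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\rho_\lambda)_\lambda$ be the compatible system attached to a polarized, regular algebraic, cuspidal representation $\pi$ of $\GL_n$ over a totally real or CM field, with $n$ arbitrary. We show that all of its irreducible members have the same connected monodromy group, with no prime excluded. In particular, this group is independent of $\lambda$ if $\pi$ is square-integrable at one finite place. We also show that, over a CM extension, $\pi$ is built from cuspidal representations with simple monodromy, and we determine which irreducible semisimple groups occur. The main step deduces from the vanishing of the adjoint Selmer group that complex conjugation acts on the monodromy group as a Chevalley involution.
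\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main results}

Let $F$ be totally real or imaginary CM, and let $\pi$ be a polarized, regular algebraic, cuspidal automorphic representation of $\GL_n(\bb{A}_F)$. For brevity we call such a $\pi$ \emph{polarized cuspidal}. Let $G_\lambda$ be the Zariski closure of the image of the associated Galois representation $\rho_{\pi,\lambda}$. The conjectures of Langlands and Serre suggest three questions. Is $G_\lambda^\circ$ independent of $\lambda$? Does $\pi$ arise by functoriality from the simple factors of this group? Which groups occur?

The expected irreducibility of $\rho_{\pi,\lambda}$ is a first step towards these questions. It is known at a positive density set of primes \cite{PT15}. Feng and Whitmore \cite{FW25}, following \cite{Xia19}, prove it at a density one set of primes when $7\nmid n$ and either $4\nmid n$ or $n/4$ is prime. On the groups themselves, some of the earlier results are listed in Table \ref{tab}. See also \cite{Dai26,Spin26,TypeA26} for recent work on type $G_2$, on spin groups and on type $A$.

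\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c}
Conclusion & Primes & Reference\\
\hline
the formal character is independent of $\lambda$ & all & Serre; see \cite{Hui23}\\
\hline
the Weyl group depends only on a Frobenius class & density one & \cite{LP92}\\
\hline
$G_\lambda^\circ$ is independent of $\lambda$, for certain groups of type $A$ & all & \cite{Hui18}
\end{tabular}
\caption{Results on monodromy groups in compatible systems}
\label{tab}
\end{table}

The formal character does not determine the group, even among irreducible groups. It cannot distinguish $\mathrm{Sp}_{2m}$ from $\mathrm{SO}_{2m}$, or an odd spin group from a product of smaller ones. Our first theorem says that this ambiguity never arises, at any prime.

\begin{theorem}\label{thm:indep}
Let $\pi$ be a polarized cuspidal representation of $\GL_n(\bb{A}_F)$.
\begin{enumerate}
\item There is a connected reductive group $G_\pi\subset\GL_n(\bb{C})$ such that, for every $\lambda$, the group $G_\lambda^\circ$ is conjugate to $G_\pi$ if and only if $\rho_{\pi,\lambda}$ is irreducible.
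\item Let $\pi_1,\dots,\pi_s$ be polarized cuspidal over $F$, of any ranks. Up to conjugacy, the connected monodromy group of $\bigoplus_a\rho_{\pi_a,\lambda}$ is the same for all $\lambda$ at which every $\rho_{\pi_a,\lambda}$ is irreducible.
\end{enumerate}
\end{theorem}

The irreducibility conjecture for $\pi$ is therefore equivalent to the independence of $\lambda$ of $G_\lambda^\circ$. We also obtain the following unconditional statement.

\begin{corollary}\label{cor:square}
If each $\pi_a$ is essentially square-integrable at some finite place, then the connected monodromy group of $\bigoplus_a\rho_{\pi_a,\lambda}$ is the same for every $\lambda$.
\end{corollary}

Theorem \ref{thm:indep} rests on a potential answer to the second question. Call an irreducible, almost simple subgroup of $\GL_m$ \emph{primitive} if it is one of the following: a special linear, symplectic or special orthogonal group in its standard representation; a spin or half-spin group; or one of $G_2$, $\mathrm{Sp}_6$, $E_6$, $E_7$ in dimension $7$, $14$, $27$, $56$ respectively.

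\begin{theorem}\label{thm:factor}
Let $\pi$ be polarized cuspidal. There are a finite imaginary CM extension $F'/F$, algebraic Hecke characters $\chi_j$ of $F'$, polarized cuspidal representations $\pi_{ij}$ over $F'$ with $G_{\pi_{ij}}^{\mathrm{der}}$ primitive, and symmetric or exterior power functors $S_{ij}$, such that for every $\lambda$
\[
\rho_{\pi,\lambda}|_{G_{F'}}\cong\bigoplus_j\Bigl(\rho_{\chi_j,\lambda}\otimes\bigotimes_i S_{ij}(\rho_{\pi_{ij},\lambda})\Bigr).
\]
\end{theorem}

Theorem \ref{thm:descent} proves more: every irreducible representation of the simply connected cover of $G_\pi^{\mathrm{der}}$ with distinct Hodge--Tate weights is potentially automorphic. Our last theorem answers the third question for irreducible groups.

\begin{theorem}\label{thm:exist}
Let $G\subset\GL_n(\bb{C})$ be connected, semisimple and irreducible. Then $G$ is conjugate to $G_\pi^{\mathrm{der}}$ for a polarized cuspidal $\pi$ over some CM field if and only if every weight of $G$ on $\bb{C}^n$ has multiplicity one.
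\end{theorem}

\subsection{Summary of the method}

The plan of factoring $\rho_{\pi,\lambda}$ at one good prime and applying potential automorphy to the factors is due to Feng and Whitmore. It meets two difficulties. The factors must be defined over a CM field, and they must be odd. In \cite{FW25} the first is handled with Weil numbers, and the second is the reason for their restriction on the power of $2$ dividing $n$. The same obstacle appears in \cite{CEG22}.

Section \ref{sec:chevalley} removes both difficulties at once. By a theorem of Thorne \cite{Tho22}, extending \cite{NT23}, the adjoint Selmer group of $\rho_{\pi,\lambda}$ vanishes. Each summand of the adjoint representation therefore satisfies an inequality between its Hodge--Tate weights and its invariants under complex conjugation. The sum of these inequalities is an equality, so each of them is an equality. For the Lie algebra of the monodromy group, this forces every complex conjugation to act as a Chevalley involution. The numerology is the familiar one behind the Taylor--Wiles method \cite{CHT08}. Here it is used to deduce oddness, which is usually its hypothesis.

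Section \ref{sec:descent} deduces potential automorphy for the factors. Section \ref{sec:indep} identifies the monodromy of each factor at an arbitrary prime of irreducibility. For spin groups we use the accompanying standard representation, as \cite{FW25} does for $\mathrm{Spin}_7$. For symplectic and orthogonal groups we use the sign theorem of Bella\"iche and Chenevier \cite{BC11}. Section \ref{sec:exist} proves Theorem \ref{thm:exist} by lifting residual representations with large image, in the manner of \cite{Pat16,BCE19}, using the lifting theorem of \cite{FKP21}.

\subsection{Limitations}

We do not prove the irreducibility conjecture. For a general $\pi$, Theorem \ref{thm:indep} therefore falls short of independence of $\lambda$ at all primes: it shows that reducibility is the only possible obstruction. We treat identity components only, and we do not compare Frobenius conjugacy classes inside $G_\pi$. The field $F'$ in Theorem \ref{thm:factor} need not be solvable over $F$. Regularity of the weight is used throughout.

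\subsection{Notation}

A \emph{prime} $\lambda$ is a pair $(\ell,\iota)$ with $\iota:\Qlbar\xrightarrow{\sim}\bb{C}$, and we use $\iota$ to view monodromy groups over $\bb{C}$. A Galois representation is \emph{strongly irreducible} if its connected monodromy group acts irreducibly. Such a representation has no non-trivial self-twist. We write $\ol r$ for the semisimplified reduction of $r$, and $K^+$ for the maximal totally real subfield of a CM field $K$.

If $F$ is totally real, we choose a quadratic CM extension whose character is not a self-twist of any representation under consideration. Base change to it preserves cuspidality, irreducibility at every prime, and connected monodromy groups. We therefore assume from now on that $F$ is imaginary CM.

\section{Representation-theoretic preliminaries}

\subsection{Compatible systems}

By a compatible system $\mc{R}=(\mc{R}_\lambda)_\lambda$ of a number field $K$ we mean a weakly compatible system as in \cite[\S5.1]{BLGGT14}, with semisimple members and with coefficient field embedded in $\bb{C}$. By theorems of Serre (see \cite[Theorem 2.4]{Hui23}), its formal character is independent of $\lambda$. So is the field $K^\circ$ cut out by the component group of its monodromy.

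\begin{lemma}\label{lem:match}
Let $\mc{R}_1,\dots,\mc{R}_s$ be compatible systems of $K$. Let $X_\lambda$ be the character group of a maximal torus in the monodromy group of $\bigoplus_i\mc{R}_{i,\lambda}$. For any $\lambda,\lambda'$ there is an isomorphism $X_\lambda\to X_{\lambda'}$ that carries the weights of $\mc{R}_{i,\lambda}$ to those of $\mc{R}_{i,\lambda'}$, with multiplicity, for each $i$.
\end{lemma}

\begin{proof}
Choose $N$ larger than all the ranks and apply Serre's theorem to $\bigoplus_i\mc{R}_i^{\oplus N^i}$. The multiplicity of a weight in $\mc{R}_i$ is the $i$th digit, in base $N$, of its multiplicity in this sum.
\end{proof}

\begin{proposition}\label{prop:larsen}
Let $\mc{R}$ be a compatible system of $K$. The following hold for all $\lambda$ above a density one set of primes $\ell$.
\begin{enumerate}
\item If $r$ is an irreducible constituent of $\mc{R}_\lambda|_{G_{K^\circ}}$, then $\ol r|_{G_{K^\circ(\zeta_\ell)}}$ is irreducible.
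\item If $\mc{R}$ is regular and $\mc{R}_\lambda$ is irreducible, then $\ol{\mc{R}_\lambda}|_{G_{K(\zeta_\ell)}}$ is irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (2) is contained in \cite[Proposition 5.3.2]{BLGGT14}. For (1), restrict the coefficients to $\bb{Q}$ and apply \cite[Proposition 5.2.2]{BLGGT14}, which rests on a theorem of Larsen. It shows that the image of $G_{K^\circ}$ contains the image of $\mc{H}(\bb{Z}_\ell)$, for a simply connected semisimple group scheme $\mc{H}$, and that $\mc{H}(\bb{Z}_\ell)$ acts irreducibly on $\ol r$. This group is perfect for $\ell\geq5$, so its image lies in that of $G_{K^\circ(\zeta_\ell)}$.
\end{proof}

\subsection{Polarized Galois representations}

\begin{definition}
Let $K$ be imaginary CM. An irreducible representation $r$ of $G_K$ is \emph{odd} if there is a character $\mu$ of $G_{K^+}$ such that, for each complex conjugation $c$, some perfect symmetric pairing satisfies
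\begin{equation}\label{eq:pairing}
\langle r(\sigma)x,r(c\sigma c)y\rangle_c=\mu(\sigma)\langle x,y\rangle_c\qquad(\sigma\in G_K).
\end{equation}
\end{definition}

After possibly multiplying $\mu$ by the character of $K/K^+$, this says that $(r,\mu)$ is polarized and totally odd in the sense of \cite[\S2.1]{BLGGT14}.

For $\pi$ polarized cuspidal, the $\rho_{\pi,\lambda}$ form a regular, pure compatible system whose irreducible members are odd \cite[Theorem 2.1.1]{BLGGT14}. They are irreducible for all $\lambda$ above a positive density set of primes \cite[Theorem D]{PT15}. By Sen's theorem \cite{Sen73}, the Hodge--Tate cocharacters take values in $G_\lambda^\circ$. Regularity then implies that each weight of $G_\lambda^\circ$ on $\Qlbar^n$ has multiplicity one.

We need the following form of the sign theorem. It is due to \cite{BC11} and is part of \cite[Theorem 2.1.1]{BLGGT14}. The parity hypothesis made there holds automatically by \cite{Pat15}.

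\begin{theorem}\label{thm:sign}
Let $\Sigma$ be a regular algebraic cuspidal representation of $\GL_m$ over a totally real field, with $\Sigma\cong\Sigma^\vee\otimes\omega$. Put $\xi_\lambda=\epsilon_\ell^{1-m}\rho_{\omega,\lambda}$, where $\epsilon_\ell$ is the cyclotomic character. Then $\rho_{\Sigma,\lambda}$ preserves a perfect pairing with multiplier $\xi_\lambda$ and sign $\xi_\lambda(c)$. In particular, this sign is independent of $\lambda$.
\end{theorem}

\subsection{Potential automorphy and Selmer groups}

\begin{theorem}[{\cite[Theorems 4.5.1 and 5.5.1]{BLGGT14}}]\label{thm:pa}
Let $K$ be imaginary CM with $\zeta_\ell\notin K$. Let $r_1,\dots,r_k$ be odd $\ell$-adic representations of $G_K$, unramified almost everywhere. Suppose that each $r_i$ is potentially diagonalizable above $\ell$ with distinct Hodge--Tate weights, that $\ell\geq2(\dim r_i+1)$, and that $\ol r_i|_{G_{K(\zeta_\ell)}}$ is irreducible.

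Then each $r_i$ belongs to a compatible system of $K$. Moreover, there are a finite CM extension $F'/K$ and polarized cuspidal representations $\pi_i$ over $F'$ with $r_i|_{G_{F'}}\cong\rho_{\pi_i,\lambda}$.
\end{theorem}

A crystalline representation of an unramified extension of $\bb{Q}_\ell$ is potentially diagonalizable if its Hodge--Tate weights at each embedding differ by at most $\ell-2$ \cite[Lemma 1.4.3]{BLGGT14}. The property is preserved under twisting by de Rham characters.

Suppose that $\rho=\rho_{\pi,\lambda}$ is irreducible. For a complex conjugation $c$, put $\theta_c(g)=(g^*)^{-1}$, where $*$ is the adjoint for $\langle\,,\,\rangle_c$. Equation \eqref{eq:pairing} reads $\rho(c\sigma c)=\mu(\sigma)\theta_c(\rho(\sigma))$. There is a homomorphism
\[
\alpha:G_{F^+}\longrightarrow\Aut(\GL_n)
\]
with $\alpha(\sigma)=\Ad\rho(\sigma)$ for $\sigma\in G_F$ and $\alpha(c)=\theta_c$ for every $c$. Its derivative is the usual action of $G_{F^+}$ on $\ad\rho=\mf{gl}_n$.

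\begin{theorem}[\cite{Tho22}]\label{thm:selmer}
If $\pi$ is polarized cuspidal and $\rho_{\pi,\lambda}|_{G_{F(\zeta_{\ell^\infty})}}$ is irreducible, then $H^1_f(F^+,\ad\rho_{\pi,\lambda})=0$.
\end{theorem}

Let $W$ be a geometric representation of $G_{F^+}$. Let $t(W)$ be its number of negative Hodge--Tate weights, summed over the embeddings $F^+\hookrightarrow\Qlbar$, where $\epsilon_\ell$ has weight $-1$. Put $a(W)=\sum_{v\mid\infty}\dim W^{c_v}$. The Euler characteristic formula \cite[II.2.2]{FPR94} states that
\begin{equation}\label{eq:euler}
h^1_f(W)-h^1_f(W^\vee(1))=h^0(W)-h^0(W^\vee(1))+t(W)-a(W).
\end{equation}

\subsection{Facts about reductive groups}

An involution of a connected reductive group is a \emph{Chevalley involution} if it acts by inversion on some maximal torus. All Chevalley involutions have the same outer class, namely $-w_0$ on the based root datum.

\begin{lemma}\label{lem:involution}
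Let $\theta$ be an involution of a connected reductive group $G$, and let $\Phi^+$ be a set of positive roots.
\begin{enumerate}
\item We have $\dim(\Lie G)^\theta\geq|\Phi^+|$, with equality exactly when $\theta$ is a Chevalley involution.
\item If $\theta$ is a Chevalley involution, then every irreducible representation $U$ of $G$ has a perfect symmetric pairing $B$ with $B(gx,\theta(g)y)=B(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mf{k}$ and $\mf{p}$ be the $+1$ and $-1$ eigenspaces of $\theta$. Let $\mf{a}\subset\mf{p}$ be a Cartan subspace, with centralizer $\mf{m}$ in $\mf{k}$. Then $\dim\mf{p}-\dim\mf{k}=\dim\mf{a}-\dim\mf{m}$ by \cite{KR71}. This is at most the rank of $G$, with equality exactly when $\mf{a}$ is a Cartan subalgebra. This proves (1).

For (2), the representations $U\circ\theta$ and $U^\vee$ have the same weights, so $B$ exists and is unique up to a scalar. Since $\theta^2=1$, the transpose of $B$ has the same invariance, and so equals $\pm B$. Distinct weight spaces of a torus inverted by $\theta$ are orthogonal. Hence $B$ is non-zero on the highest weight line, and the sign is $+$.
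\end{proof}

The irreducible representations of simple Lie algebras whose weights all have multiplicity one are listed in \cite[Theorem 2.21]{FW25}. They are the primitive ones, together with the symmetric and exterior powers of the standard representation of $\mf{sl}_m$ and of its dual. We call them \emph{multiplicity-free}. The next lemma is the multiplicity-free case of a theorem of Larsen and Pink.

\begin{lemma}[{\cite[Theorem 4]{LP90}}]\label{lem:LP}
Let $V$ and $V'$ be faithful irreducible representations of semisimple Lie algebras $\mf{h}$ and $\mf{h}'$ with the same formal character. Suppose that $\mf{h}$ is simple and $V$ is multiplicity-free. Then $(\mf{h},V)\cong(\mf{h}',V')$, unless one of the following holds.
\begin{enumerate}
\item $V$ is the spin representation of $\mf{so}_{2m+1}$, and $V'$ is the tensor product of the spin representations of two or more algebras $\mf{so}_{2m_i+1}$ with $\sum m_i=m$.
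\item $V$ and $V'$ are, in some order, the standard representations of $\mf{sp}_{2m}$ and $\mf{so}_{2m}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:roots}
Let $V$ be a non-trivial multiplicity-free irreducible representation of a simple Lie algebra. A linear automorphism of the weight space that permutes the weights of $V$ also permutes the roots.
\end{lemma}

\begin{proof}
The automorphism preserves the root lattice, which is generated by differences of weights. It also preserves the invariant inner product defined by the trace form of $V$. Outside type $C_m$ with $m\geq4$, the roots are exactly the vectors of the root lattice that have the length of a root. In that remaining type $V$ is the standard representation, and the roots are the non-zero differences of weights.
\end{proof}

\section{Complex conjugation on the monodromy group}\label{sec:chevalley}

In this section $\pi$ is polarized cuspidal, and we assume that $\rho=\rho_{\pi,\lambda}$ is irreducible on $G_{F(\zeta_{\ell^\infty})}$. Put $\wt G=\bb{G}_m\cdot G_\lambda^\circ\subset\GL_n$. This group is stable under $\alpha(G_{F^+})$.

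\begin{proposition}\label{prop:chevalley}
Every complex conjugation acts on $\wt G$ as a Chevalley involution.
\end{proposition}

\begin{proof}
Let $W$ be a direct summand of the $G_{F^+}$-representation $\ad\rho$. We have $h^1_f(W)=0$ by Theorem \ref{thm:selmer}, and $h^0(W^\vee(1))=0$ because $W$ is pure of weight zero. Hence \eqref{eq:euler} gives
\begin{equation}\label{eq:ineq}
t(W)\leq a(W).
\end{equation}

Put $d=[F^+:\bb{Q}]$. Regularity gives $t(\ad\rho)=dn(n-1)/2$. Since the pairings $\langle\,,\,\rangle_c$ are symmetric, we also have $a(\ad\rho)=dn(n-1)/2$. Applying \eqref{eq:ineq} to $W$ and to a complement of $W$, we find that $t(W)=a(W)$.

As $\ad\rho$ is semisimple, we may take $W=\Lie\wt G$. Each Hodge--Tate cocharacter takes values in $\wt G$ and is regular in $\GL_n$, hence regular in $\wt G$. Thus $t(W)=d|\Phi^+|$, and so
\[
\sum_{v\mid\infty}\dim(\Lie\wt G)^{c_v}=d|\Phi^+|.
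\]
By Lemma \ref{lem:involution}(1), each of the $d$ terms is at least $|\Phi^+|$. Each is therefore equal to $|\Phi^+|$, and the same lemma gives the result.
\end{proof}

Let $H$ be the simply connected cover of the derived group of $\wt G$. Let $\Qlbar^n=\bigoplus_{j=1}^JV_j$ be the decomposition into irreducible representations of $\wt G$. The $V_j$ are pairwise non-isomorphic, since the weights have multiplicity one.

\begin{corollary}\label{cor:CM}
Let $K$ be the field cut out by $G_{F^+}\to\Out(\wt G)$.
\begin{enumerate}
\item $K$ is a CM field, and $F\subset K\subset F^\circ$.
\item For each $\sigma\in G_K$ there is $h\in H$ such that $\rho(\sigma)$ acts on every $V_j$ as a scalar multiple of $h$.
\item Each pairing $\langle\,,\,\rangle_c$ is perfect on each $V_j$.
\end{enumerate}
\end{corollary}

\begin{proof}
Elements outside $G_F$ invert the scalars, and elements of $G_{F^\circ}$ act by inner automorphisms. This gives the two inclusions. By Proposition \ref{prop:chevalley}, all complex conjugations induce the same automorphism of $K$, so $K$ is CM.

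For (2), choose $h$ with $\alpha(\sigma)=\Ad h$ on $\wt G$. Then $h^{-1}\rho(\sigma)$ centralizes $\wt G$, so it is a scalar on each $V_j$.

For (3), choose a maximal torus of $\wt G$ inverted by $\theta_c$. Its weight lines are mutually orthogonal, and each $V_j$ is a sum of them.
\end{proof}

\section{Descent and tensor product factorisation}\label{sec:descent}

We keep the notation of Section \ref{sec:chevalley}. On $G_K$, the map $\alpha$ gives a homomorphism $G_K\to H^{\mathrm{ad}}(\Qlbar)$ with Zariski dense image. An irreducible representation $U$ of $H$ therefore defines a projective representation $P_U:G_K\to\PGL(U)$. The Hodge--Tate cocharacters of $H^{\mathrm{ad}}$ are rational cocharacters of $H$. We call $U$ \emph{regular} if each of them has $\dim U$ distinct weights on $U$.

\begin{theorem}\label{thm:descent}
Let $\pi$ be a polarized cuspidal representation of $\GL_n(\bb{A}_F)$, and let $N\geq n$. The following hold for all $\lambda$ above a positive density set of primes $\ell$.
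\begin{enumerate}
\item The representation $\rho_{\pi,\lambda}$ is irreducible on $G_{F(\zeta_{\ell^\infty})}$.
\item For every regular $U$ with $\dim U\leq N$, there is a lift $r_U:G_K\to\GL(U)$ of $P_U$ that satisfies the hypotheses of Theorem \ref{thm:pa}. In particular, over a single CM extension $F'/K$, each $r_U$ is attached to a polarized cuspidal representation $\pi_U$.
\item Let $G_{F_j}$ be the stabilizer of $V_j$ in $G_F$. Then the representation of $G_{F_j}$ on $V_j$ belongs to a compatible system.
\end{enumerate}
\end{theorem}

\begin{proof}
There are only finitely many pairs $(H,U)$ with $\dim H\leq n^2$ and $\dim U\leq N$. We can therefore choose $M\geq1$, independent of $\lambda$, such that each constituent of $\End(U)$ occurs in $(\Lie H)^{\otimes k}$ for some $k\leq M$. Consider the compatible system
\[
\mc{R}_\lambda=\rho_{\pi,\lambda}\oplus\bigoplus_{k\leq M}(\rho_{\pi,\lambda}\otimes\rho_{\pi,\lambda}^\vee)^{\otimes k}.
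\]
Intersect the set of primes given by \cite{PT15} with the sets given by Proposition \ref{prop:larsen} for $\mc{R}$ and for $(\rho_{\pi,\lambda})_\lambda$. After removing finitely many primes, we may assume that $\ell\geq2N+2$, that $\ell$ is unramified in $F^\circ$, and that $\mc{R}_\lambda$ is crystalline with Hodge--Tate weights differing by at most $\ell-2$. Write $\rho=\rho_{\pi,\lambda}$.

The reduction $\ol\rho$ is irreducible on $G_{F(\zeta_\ell)}$. The extension $F(\zeta_{\ell^\infty})/F(\zeta_\ell)$ is procyclic and pro-$\ell$, and $\ell>n$. Clifford theory now gives (1).

We turn to (2), and put $m=\dim U$. The constituents of $\End(U)$ are subrepresentations of $\mc{R}_\lambda|_{G_K}$, so $P_U$ is crystalline at each $v\mid\ell$. A crystalline projective representation has a crystalline lift \cite[\S3.2]{Pat19}, \cite[Proposition 6.5]{Con11}. Let $r_v$ be such a lift of $P_U|_{G_{K_v}}$. The differences of its Hodge--Tate weights are weights of $\End(U)$, so $r_v$ is regular and potentially diagonalizable.

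Next let $r$ be any continuous lift of $P_U$ to $\GL(U)$. It is strongly irreducible, and we claim that it is odd. For a complex conjugation $c$, the involution $\theta=\alpha(c)$ of $H$ is a Chevalley involution by Proposition \ref{prop:chevalley}. Let $B$ be the symmetric pairing of Lemma \ref{lem:involution}(2). If $\alpha(\sigma)=\Ad h$, then $\alpha(c\sigma c)=\Ad\theta(h)$. Hence
\[
B(r(\sigma)x,r(c\sigma c)y)=\mu(\sigma)B(x,y)
\]
for a character $\mu$ of $G_K$. The symmetry of $B$ gives $\mu(c\sigma c)=\mu(\sigma)$, so $\mu$ extends to $G_{K^+}$. The character $\mu|_{G_K}$ does not depend on $c$, since $r^c\cong r^\vee\otimes\mu$ and $r$ has no self-twist. This proves the claim.

We now choose the lift to be de Rham, by the argument of \cite[Theorem 3.2.10]{Pat19}. By Tate's theorem, $P_U$ has a lift $r_0$ that is unramified almost everywhere \cite[Proposition 5.3]{Con11}. Every $\ell$-adic character is an $m$th power up to a character of finite order, so we may assume that $\det r_0$ has finite order.

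At $v\mid\ell$, the representation $r_0$ is a twist of $r_v$. Its Sen weights at an embedding $\tau$ are therefore all congruent modulo $\bb{Z}$ to some $a_\tau\in\frac1m\bb{Z}$. Since $r_0^c$ is a finite order twist of $r_0^\vee$, we may choose these numbers with $a_{\tau c}=-a_\tau$. As $K$ is CM, some algebraic Hecke character has Hodge--Tate weights $(ma_\tau)_\tau$. Let $\psi$ be an $m$th root of its Galois character, up to finite order, and put $r_U=r_0\otimes\psi^{-1}$. At each $v\mid\ell$, this is the twist of $r_v$ by a character with integral Sen weights, and such a character is de Rham. Thus $r_U$ is regular and potentially diagonalizable.

It remains to check residual irreducibility. As a representation of $H^{\mathrm{ad}}$, the space $\End(U)$ is the sum of one trivial representation and of irreducible representations of dimension greater than one. By Proposition \ref{prop:larsen}(1), the latter have irreducible reductions on $G_{F^\circ(\zeta_\ell)}$. The trivial representation of this group therefore occurs only once in the semisimplification of $\ol r_U\otimes\ol r_U^\vee$. This forces $\ol r_U$ to be irreducible on $G_{F^\circ(\zeta_\ell)}\subset G_{K(\zeta_\ell)}$, and proves (2).

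For (3), the field $F_j$ lies between $F$ and $K$, so it is CM. The representation $V_j$ of $G_{F_j}$ is odd by Corollary \ref{cor:CM}(3). It is regular and potentially diagonalizable by the choice of $\ell$. Its reduction is irreducible on $G_{F^\circ(\zeta_\ell)}$ by Proposition \ref{prop:larsen}(1). Theorem \ref{thm:pa} applies.
\end{proof}

For the rest of this section and the next, we take $N=n+1$ and fix a prime $\lambda_0$ as in Theorem \ref{thm:descent}. The objects $H$, $K$, $V_j$ and $F'$ refer to $\lambda_0$.

Write $H=\prod_iH_i$ with each $H_i$ almost simple, and write $V_j=\boxtimes_iV_{ij}$. We omit the trivial $V_{ij}$. The others are multiplicity-free and regular, because $V_j$ is. Let $\mc{S}_{ij}$ be the compatible system of $F'$ attached to $\pi_{V_{ij}}$, and let $\mc{V}_j$ be the compatible system of $F_j$ that contains $V_j$.

\begin{corollary}\label{cor:factor}
There are algebraic Hecke characters $\chi_j$ of $F'$ such that, for every $\lambda$ and every $j$,
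\[
\rho_{\pi,\lambda}\cong\Ind_{G_{F_j}}^{G_F}\mc{V}_{j,\lambda},\qquad
\mc{V}_{j,\lambda}|_{G_{F'}}\cong\rho_{\chi_j,\lambda}\otimes\bigotimes_i\mc{S}_{ij,\lambda}.
\]
Moreover, $\rho_{\pi,\lambda}|_{G_{F'}}\cong\bigoplus_j\mc{V}_{j,\lambda}|_{G_{F'}}$.
\end{corollary}

\begin{proof}
By the Chebotarev density theorem it suffices to treat $\lambda_0$. There $G_F$ permutes the $V_j$ transitively, which gives the first and last isomorphisms. By Corollary \ref{cor:CM}(2), the representations $V_j$ and $\bigotimes_ir_{V_{ij}}$ of $G_K$ have the same projectivization, so they differ by a character. This character is de Rham, and so comes from an algebraic Hecke character.
\end{proof}

\section{Independence of the prime}\label{sec:indep}

\subsection{Reduction to the simple factors}

\begin{lemma}\label{lem:strong}
For any prime $\lambda$, the representation $\rho_{\pi,\lambda}$ is irreducible if and only if every $\mc{V}_{j,\lambda}$ is strongly irreducible. In that case every $\mc{S}_{ij,\lambda}$ is strongly irreducible.
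\end{lemma}

\begin{proof}
Suppose that $\mc{V}_{j,\lambda}$ is strongly irreducible. Its translates in the induced representation are pairwise non-isomorphic on every open subgroup, by regularity. Hence $\rho_{\pi,\lambda}$ is irreducible.

Conversely, suppose that $\rho_{\pi,\lambda}$ is irreducible. Then so is $\mc{V}_{j,\lambda}$. If it is not strongly irreducible, its constituents under the connected monodromy group are pairwise non-isomorphic, number at least two, and are permuted transitively by $G_{F_j}$. By Jordan's lemma, some $\sigma\in G_{F_j}$ fixes none of them. The trace of $\mc{V}_{j,\lambda}$ then vanishes on the component of $\sigma$.

The field cut out by the component group is independent of the prime. By the Chebotarev density theorem, the trace of $\mc{V}_{j,\lambda_0}$ also vanishes on the component of $\sigma$. This is impossible, because the connected monodromy group at $\lambda_0$ spans $\End(V_j)$. The last assertion follows from Corollary \ref{cor:factor}.
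\end{proof}

\subsection{Symplectic and orthogonal factors}

A self-dual factor need not have an algebraic twist that descends to a totally real field, because its weights may have mixed parity (compare \cite{Pat19}). We correct the parity with a dihedral representation.

\begin{lemma}\label{lem:sign}
Let $E$ be imaginary CM. Let $\Pi$ be a polarized cuspidal representation of $\GL_{2m}(\bb{A}_E)$ with $\Pi\cong\Pi^\vee\otimes\nu$ for an algebraic Hecke character $\nu$. Then the strongly irreducible members of $(\rho_{\Pi,\lambda})_\lambda$ are either all symplectic or all orthogonal, up to similitude.
\end{lemma}

\begin{proof}
We may assume that some member is strongly irreducible, so that $\Pi$ has no self-twist. The two dualities give $\Pi^c\cong\Pi\otimes\chi$ with $\chi$ algebraic, and then $\chi\chi^c=1$. At each infinite place we have $\chi_v(z)=(z/\bar z)^{a_v}$ with $a_v\in\bb{Z}$.

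The restriction of $\chi$ to $\bb{A}_{E^+}^\times$ is trivial on norms and at the real places, so it is trivial. Hence $\chi=\psi_0/\psi_0^c$ for a unitary Hecke character $\psi_0$. Up to finite order, the restriction of $\psi_0$ to $\bb{A}_{E^+}^\times$ is a square $\eta^2$. Dividing $\psi_0$ by $\eta\circ N_{E/E^+}$, we arrange that $\psi_{0,v}(z)=(z/|z|)^{a_v}$.

The representation $\Pi\otimes\psi_0$ is invariant under $c$, so it is the base change of a cuspidal representation $\Pi^+$ over $E^+$ \cite{AC89}. The character $\nu\psi_0^2$ is also invariant under $c$, again because there are no self-twists. Hence $\Pi^+\cong(\Pi^+)^\vee\otimes\nu^+$ for one of its two descents $\nu^+$.

Choose a quadratic CM extension $E_1\neq E$ of $E^+$. Choose a Hecke character $\psi_1$ of $E_1$ with $\psi_{1,v}(z)=(z/|z|)^{b_v}$, where each $b_v$ is large and congruent to $a_v$ modulo $2$. Put
\[
\Sigma=\AI_{E_1}^{E^+}(\Pi^+_{E_1}\otimes\psi_1).
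\]
The base change $\Pi^+_{E_1}$ is cuspidal, as $\Pi$ has no self-twist. The parity of the $b_v$ makes $\Sigma$ algebraic, and their size makes it regular and hence cuspidal. We have $\Sigma\cong\Sigma^\vee\otimes\omega$, where $\omega$ is the product of $\nu^+$ and the central character of $\AI(\psi_1)$.

The product of the base changes of $\psi_0$ and $\psi_1$ to $EE_1$ is algebraic. Its induction to $E$, suitably Tate twisted, is a compatible system $(s_\lambda)_\lambda$ of rank two with
\[
\rho_{\Sigma,\lambda}|_{G_E}\cong\rho_{\Pi,\lambda}\otimes s_\lambda.
\]
Suppose that $\rho_{\Pi,\lambda}$ is strongly irreducible, and let $\varepsilon_\lambda$ be the sign of its pairing. The right hand side is irreducible by regularity and Mackey's criterion. The product of the pairing on $\rho_{\Pi,\lambda}$ with the determinant pairing on $s_\lambda$ has sign $-\varepsilon_\lambda$. By the choice of $\omega$, it has the same multiplier on $G_E$ as the pairing of Theorem \ref{thm:sign}. The two pairings are proportional by Schur's lemma, so $\varepsilon_\lambda$ is independent of $\lambda$.
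\end{proof}

\subsection{The monodromy of a simple factor}

\begin{proposition}\label{prop:simple}
Suppose that $\mc{S}_{ij,\lambda}$ is strongly irreducible. Then its derived monodromy Lie algebra, with its representation, is isomorphic to $(\Lie H_i,V_{ij})$.
\end{proposition}

\begin{proof}
The weights of the derived Lie algebra are obtained from those of the monodromy group by subtracting their mean. They are therefore the same at $\lambda$ and at $\lambda_0$, and we need only exclude the two cases of Lemma \ref{lem:LP}. In case (2), the representation $\mc{S}_{ij,\lambda_0}$ is self-dual up to a de Rham character. The same then holds for $\pi_{V_{ij}}$, and Lemma \ref{lem:sign} excludes this case.

Suppose that we are in case (1), and let $U$ be the standard representation of $\Lie H_i=\mf{so}_{2m+1}$. In the usual coordinates, the vectors $e_k$ and $e_k\pm e_l$ are differences of weights of the spin representation. Hence $U$ is regular. As $\dim U\leq n+1$, Theorem \ref{thm:descent} gives a compatible system $\mc{T}$ attached to $\pi_U$.

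Apply Lemma \ref{lem:match} to $\mc{S}_{ij}$ and $\mc{T}$. For their joint monodromy group at $\lambda$, the weights of $\mc{S}_{ij,\lambda}$ take the form $a+\frac12\sum_k\pm e_k$, and those of $\mc{T}_\lambda$ are $b$ and $b\pm e_k$. The vectors $e_k$ are the edges of the cube formed by the first set of weights. They are therefore short roots of the algebras $\mf{so}_{2m_i+1}$.

The reflection in $e_k$ permutes the weights of $\mc{T}_\lambda$, so it fixes their mean $b$ and exchanges $b+e_k$ with $b-e_k$. The irreducible constituent containing $b+e_k$ thus contains $b$ and $b-e_k$. Since $b$ has multiplicity one, $\mc{T}_\lambda$ is strongly irreducible.

Now choose $e_k$ and $e_l$ in different simple ideals. The set of weights of an irreducible representation is a product over the simple ideals, so $b+e_k+e_l$ is a weight of $\mc{T}_\lambda$. This is a contradiction.
\end{proof}

\subsection{Proofs of the main results}

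\begin{proof}[Proof of Theorem \ref{thm:indep}]
We begin with (2). Suppose that every $\rho_{\pi_a,\lambda}$ and every $\rho_{\pi_a,\lambda'}$ is irreducible. Apply Corollary \ref{cor:factor} to each $\pi_a$. Restrict the systems of the $\pi_a$, all the factors $\mc{S}_{ij}$ and all the characters $\chi_j$ to one number field. Let $\widehat G_\lambda$ be the connected monodromy group of their sum, and let $\varphi:X_\lambda\to X_{\lambda'}$ be given by Lemma \ref{lem:match}.

Every simple ideal of $\Lie\widehat G_\lambda$ acts non-trivially on some $\mc{S}_{ij,\lambda}$. The roots of $\widehat G_\lambda$ are therefore the union of the roots of these factors, and the same holds at $\lambda'$. By Lemma \ref{lem:strong} and Proposition \ref{prop:simple}, each factor has the same simple Lie algebra and representation at the two primes. Since $\varphi$ matches its weights, Lemma \ref{lem:roots} shows that $\varphi$ matches its roots.

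The map $\varphi$ is an isometry for the Weyl-invariant inner products defined by the weights of the sum, so it also matches the coroots. It is thus an isomorphism of root data. It induces an isomorphism $\widehat G_\lambda\cong\widehat G_{\lambda'}$ under which $\bigoplus_a\rho_{\pi_a,\lambda}$ and $\bigoplus_a\rho_{\pi_a,\lambda'}$ have the same character. The images of these two representations are conjugate, which proves (2).

For (1), put $G_\pi=G_{\lambda_0}^\circ$. If $\rho_{\pi,\lambda}$ is irreducible, then $G_\lambda^\circ$ is conjugate to $G_\pi$ by (2). Conversely, suppose that the two groups are conjugate. Then $G_\lambda^\circ$ has exactly $J$ irreducible constituents, so each of the $J$ summands $\mc{V}_{j,\lambda}$ is strongly irreducible. Lemma \ref{lem:strong} shows that $\rho_{\pi,\lambda}$ is irreducible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:square}]
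If the original field is totally real, we choose the quadratic CM extension to be split at the given places. At a square-integrable place, local-global compatibility \cite{TY07,Car14} shows that the Weil--Deligne representation of $\rho_{\pi_a,\lambda}$ is indecomposable, whether or not the place divides $\ell$. Since $\rho_{\pi_a,\lambda}$ is semisimple, it is irreducible for every $\lambda$. Now apply Theorem \ref{thm:indep}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
By the classification of multiplicity-free representations, we can write $V_{ij}=S_{ij}(U_{ij})$ with $U_{ij}$ primitive. Here $S_{ij}$ is the first symmetric power if $V_{ij}$ is itself primitive. A repeated Hodge--Tate weight on $U_{ij}$ would give one on $V_{ij}$, so $U_{ij}$ is regular.

Put $\pi_{ij}=\pi_{U_{ij}}$. Its Galois representation at $\lambda_0$ is irreducible, with derived monodromy group the image of $H_i$ in $\GL(U_{ij})$. Thus $G_{\pi_{ij}}^{\mathrm{der}}$ is primitive. The representations $S_{ij}(r_{U_{ij}})$ and $r_{V_{ij}}$ differ by a de Rham character. Absorbing these characters into $\chi_j$ in Corollary \ref{cor:factor} gives the theorem.
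\end{proof}

\section{Realising the multiplicity-free groups}\label{sec:exist}

We use the following case of a theorem of Fakhruddin, Khare and Patrikis.

\begin{theorem}[{\cite[Theorem A]{FKP21}}]\label{thm:FKP}
Let $G$ be a split semisimple group with a Chevalley involution $\theta$, and put $\mc{G}=G\rtimes\langle\theta\rangle$. Let $\ell$ be sufficiently large in terms of $G$. Let $E^+$ be totally real, and let $\ol r:G_{E^+}\to\mc{G}(\bb{F}_\ell)$ send each complex conjugation to a conjugate of $\theta$. Let $E$ be the quadratic extension cut out by $\mc{G}/G$.

Suppose that $[E(\zeta_\ell):E]=\ell-1$ and that $\ol r|_{G_{E(\zeta_\ell)}}$ is absolutely irreducible in $G$. Suppose also that $\ol r$ is unramified away from $\ell$, and that it has a regular de Rham lift $r_v$ at each $v\mid\ell$.

Then $\ol r$ has a geometric lift $r$ whose image is Zariski dense in $\mc{G}$. At each $v\mid\ell$, one can require $r$ to lie on a prescribed component, containing $r_v$, of the potentially semistable lifting ring.
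\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The weights of $G_\pi$ have multiplicity one. If $G_\pi^{\mathrm{der}}$ is irreducible, then the centre of $G_\pi$ consists of scalars, so the weights of $G_\pi^{\mathrm{der}}$ also have multiplicity one. This proves necessity.

Conversely, suppose that the weights of $G$ have multiplicity one. We may assume that $n>1$. Choose a split model of $G\subset\GL_n$, a Chevalley involution $\theta$, and a cocharacter $\gamma$ of $G$ with $n$ distinct weights. Take $\ell\geq2n+2$ so large that Theorem \ref{thm:FKP} applies and $G(\bb{F}_\ell)$ acts absolutely irreducibly on $\bb{F}_\ell^n$.

By \cite[Proposition 3.2]{Cal12}, any finite group occurs as a Galois group over a totally real field, with prescribed complex conjugations, and disjointly from any given number field. We thus obtain a surjection $\ol r:G_{E^+}\to\mc{G}(\bb{F}_\ell)$ that sends complex conjugations to conjugates of $\theta$, and whose splitting field is linearly disjoint from $\bb{Q}(\zeta_\ell)$. After a totally real base change \cite[Lemma 4.1.2]{CHT08}, we may keep these properties and assume that $\ol r$ is unramified away from $\ell$ and trivial above $\ell$. The field $E$ is CM.

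For $v\mid\ell$, take $r_v=\gamma\circ\epsilon_\ell^{\ell-1}$, and choose a crystalline component containing it. Let $r$ be the lift given by Theorem \ref{thm:FKP}, and view $r|_{G_E}$ as an $n$-dimensional representation. Above $\ell$ it lies on the same component as a sum of crystalline characters with distinct weights, so it is regular and potentially diagonalizable. Its reduction is irreducible on $G_{E(\zeta_\ell)}$.

For each complex conjugation $c$, the involutions $r(c)$ and $\theta$ have fixed spaces of the same dimension on $\Lie G$, because $\ell$ is odd. By Lemma \ref{lem:involution}, $r(c)$ acts as a Chevalley involution and $r|_{G_E}$ is odd.

Theorem \ref{thm:pa} now gives a polarized cuspidal $\pi$ over a CM extension $E'/E$ with $\rho_{\pi,\lambda}\cong r|_{G_{E'}}$. This representation is irreducible, with monodromy group $G$. By Theorem \ref{thm:indep}, $G_\pi$ is conjugate to $G$.
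\end{proof}

\end{document}
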